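\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sR}{\mathscr R}
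\newcommand{\sS}{\mathscr S}
\newcommand{\sHom}{\mathscr H\!om}

\title{On the Exponent in the Fibred Power Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:X\to Y$ be a fibre space whose general fibre $F$ is of general type and of dimension $d$. By the fibred power theorem of Caporaso-Harris-Mazur, Hassett and Abramovich, the $n$-th fibre power of $X$ over $Y$ dominates a variety of general type when $n$ is large enough in terms of $f$. We make this theorem effective and show that $n\geqslant C_d\vol(F)$ suffices, where $C_d$ depends only on $d$. The bound is independent of the base and of the singular fibres, and its linear growth is optimal in every dimension. In particular, the preimage in $M_{g,n}$ of every subvariety of $M_g$ is of general type for $n\geqslant 86g$.
\end{abstract}

\tableofcontents

\section*{Introduction}
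\addcontentsline{toc}{section}{Introduction}

The fibred power theorem, also called the correlation theorem, concerns a surjective morphism $f:X\to Y$ with connected fibres between smooth complex projective varieties (a \emph{fibre space}) whose geometric generic fibre $F$ is of general type and of dimension $d\geqslant1$. Let $X^n_Y$ be the component of $X\times_Y\cdots\times_YX$ ($n$ factors) which dominates $Y$. The theorem says that, for $n$ sufficiently large, there is a dominant rational map
\[
X^n_Y\dashrightarrow W
\]
onto a positive-dimensional variety of general type. It was proved for $d=1$ and conjectured in general by Caporaso, Harris and Mazur \cite{CHM97}. Hassett \cite{Has96} treated $d=2$, Abramovich \cite{Abr97} the general case, and Ascher and Turchet \cite{AT16} a logarithmic version. This is the geometric step in the deduction of uniform bounds for rational points from Lang's conjecture \cite{CHM97,AV96}. There $n$ is the number of rational points of a fibre which are forced to satisfy an algebraic relation.

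How large must $n$ be? The proofs just cited give no value. They take $n$ large enough for the positivity of the relative canonical bundle to outweigh the negativity of the base and the singularities of a finite quotient, and all three depend on the family. Values are known for particular families of curves. The universal family is studied in \cite{Log03}, and the locus of $n$-pointed hyperelliptic curves of genus $g$ is of general type exactly when $n\geqslant 4g+7$ \cite{BM21}. We know of no explicit bound in the literature which is valid for all families, even for $d=1$. In this article we give such a bound and determine the order of growth of the exponent.

We write $P_m(F)$ for the plurigenera of $F$, $\vol(F)$ for its canonical volume, and $e(F)$ for the largest order of an element of the finite group $\Bir(F)$. Viehweg's variation of $f$ is denoted by $\Var(f)$. Fix an integer $m\geqslant1$ such that the $m$-canonical map of $F$ is birational onto its image, and put
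\begin{equation}\label{eq_aN}
a:=(d+2)m+1,\qquad N:=\Var(f)+(d+2)P_m(F)-1.
\end{equation}

\begin{mainthm}[Main Theorem]\label{thm_main}
Let $f:X\to Y$ be as above. Then $N\leqslant P_a(F)$, and $X^n_Y$ admits a dominant rational map onto a variety of general type of dimension $nd+\Var(f)$ under either of the following conditions:
\begin{itemize}
\item[\rm(I)] $n>aN$ and $n\geqslant e(F)$;
\item[\rm(II)] $n\geqslant C_d\vol(F)$, where $C_d$ is a constant depending only on $d$.
\end{itemize}
On the other hand, for every $d$ there are such fibre spaces, with $\vol(F)$ arbitrarily large, for which $X^n_Y$ is rational whenever $n\leqslant\vol(F)$.
\end{mainthm}

The constant $C_d$ is explicit in terms of the constants for pluricanonical birationality \cite{HM06,Tak06} and for the order of $\Bir(F)$ \cite{HMX13}, see \eqref{eq_Cd}. We do not determine its best value. In low dimension one obtains the following numbers.

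\begin{mainthm}\label{thm_low}
Let $g\geqslant2$ and let $Z\subseteq M_g$ be an irreducible subvariety. The preimage of $Z$ in $M_{g,n}$ is of general type for $n\geqslant 86g$. If $Z$ is not contained in the hyperelliptic locus, then $n\geqslant 24g-15$ suffices.

For a family of surfaces of general type whose minimal models have invariants $K^2$ and $\chi$, the conclusion of the Main Theorem holds for $n>4410K^2+21\chi$.
\end{mainthm}

As in \cite{CHM97,Abr97}, the problem reduces to one about finite quotients of families of maximal variation. Most of the article is devoted to the following statement.

\begin{mainthm}\label{thm_equiv}
Suppose that $\Var(f)=\dim Y$. Let $G$ be a finite group acting on $X$ and $Y$ compatibly with $f$, faithfully on $X$, and let $G_0$ be the kernel of the action on $Y$. If $n>aN$ and every element of $G_0$ has order at most $n$, then $X^n_Y/G$ is of general type. In particular, $X^n_Y$ is of general type for all $n>aN$.
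\end{mainthm}

Let us describe the proof. Let $W$ be a smooth model of $X_Y^n/G$. Its canonical class is the sum of a contribution of the fibres, shared among the $n$ factors, and a contribution of the base, which may be negative. We show that $aN$ factors compensate for the base.
\begin{itemize}
\item Evaluating $m$-canonical forms at $N$ of the $n$ points embeds the pull-back of $f_*K_{X/Y}^{\otimes m}$ into a sum of $N$ line bundles. Call $\sS$ its saturation and $\sQ$ the quotient. By the positivity of direct images both sheaves are semipositive, so the degree of $\sQ$ is controlled by these $N$ factors.
\item The tangent directions of the base are detected by the second fundamental form of $\sS$, which has values in $\sHom(\sS,\sQ)$. The main observation is that this form loses no information when it is evaluated on only $d+2$ general vectors of $\sS$. Indeed, $d+2$ general pluricanonical forms map a fibre birationally onto a hypersurface of $\PP^{d+1}$, and within the resulting family a hypersurface is determined, up to finitely many choices, by $N$ of its points.
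\item Hence the image of the second fundamental form has degree at most $(d+2)\deg\sQ$. The factor here is $d+2$ rather than the rank of $\sS$, and this is what makes the bound linear in the volume.
\end{itemize}
All sheaves are saturated on $W$ itself. For this reason the quotient singularities lying over degenerate fibres never have to be analysed.

Several ingredients are borrowed. The weak positivity of direct images, and the use of determinants on fibre powers, are due to Viehweg \cite{Vie83,Vie95}. Measuring a canonical class by slopes with respect to movable classes follows Campana-Peternell \cite{CP11} and Campana-P\u aun \cite{CP19}. The map $J$ in \S\ref{sec_proj} is a form of the classical characteristic map of a family of morphisms \cite{Hor73}. The inequality $N\leqslant P_a(F)$ is a bound on the number of moduli, of the kind proved for surfaces in \cite{Cat84}.

Section \ref{sec_prelim} contains the preliminaries, including the slope inequality and the reduction to Theorem \ref{thm_equiv}. Projections to $\PP^{d+1}$ are studied in \S\ref{sec_proj}, and the sheaves $\sS$ and $\sQ$ in \S\ref{sec_pos}. We prove Theorem \ref{thm_equiv} in \S\ref{sec_equiv} and deduce the other two theorems in \S\ref{sec_end}.

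\section{Preliminary Results}\label{sec_prelim}

We use the same symbol for a line bundle and for its divisor class, and $D\leqslant D'$ means that $D'-D$ is linearly equivalent to an effective divisor.

\subsection{Three Facts on Fibre Spaces}\label{ss_facts}

\paragraph{(A) Neat models} \cite[Lemma 7.3]{Vie83}. Let $g_0:W_0\to B_0$ be a fibre space. There are birational morphisms $W\to W_0$ and $B\to B_0$ from smooth projective varieties such that $g_0$ lifts to a morphism $g:W\to B$, and every prime divisor of $W$ whose image in $B$ has codimension at least $2$ is exceptional over $W_0$.

\paragraph{(B) Semistable reduction in codimension one} \cite{KKMS73}, \cite[Proposition 6.1]{Vie83}. Given a fibre space $X\to Y$, there are a generically finite surjection $Y'\to Y$ and a fibre space $f':X'\to Y'$, birational to the pulled back family, which is semistable outside a subset of codimension at least $2$ in $Y'$. Over the semistable locus, $K_{X'/Y'}$ is locally generated by the image of a $d$-form with logarithmic poles along the singular fibres.

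\paragraph{(C) Weak positivity} \cite[Theorem III]{Vie83}, \cite[Corollary 2.20]{Vie95}. For a fibre space $f':X'\to Y'$, let $V'$ be the restriction of $f'_*K_{X'/Y'}^{\otimes m}$ to the open set where it is locally free. Then $V'$ and its exterior powers are weakly positive. Thus, for $H$ ample on $Y'$ and integers $r,\ell\geqslant1$, there is $b\geqslant1$ such that $\Sym^{\ell b}(\bigwedge^rV')\otimes H^{\otimes b}$ is generically generated by its sections on this open set.

\subsection{Slopes with Respect to Movable Classes}

Let $W$ be a smooth projective variety. A class $\gamma\in N_1(W)_{\mathbb R}$ is called \emph{movable} if $\gamma\neq0$ and $D\cdot\gamma\geqslant0$ for all effective divisors $D$. Such a class is positive on every big divisor. We call a torsion free sheaf \emph{$\gamma$-semipositive} if $c_1(\sR)\cdot\gamma\geqslant0$ for each of its torsion free quotients $\sR$.

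This property clearly passes to quotients and direct sums. It also passes to tensor products modulo torsion, because maximal (and dually minimal) slopes with respect to $\gamma$ are additive under tensor products \cite[Theorem 4.2]{GKP16}; see also \cite{CP11}. Hence it passes to symmetric and exterior powers modulo torsion.

\begin{lemma}\label{lem_slope}
Let $\sA,\sS,\sQ$ be torsion free sheaves on $W$, with $\sS$ and $\sQ$ both $\gamma$-semipositive, and let $\beta:\sA\to\sHom(\sS,\sQ)$ be a morphism. Suppose that at a general point $w$ there are vectors $s_1,\dots,s_c$ in the fibre $\sS(w)$ such that the map
\[
\sA(w)\longrightarrow\sQ(w)^{\oplus c},\qquad D\longmapsto\big(\beta(D)s_1,\dots,\beta(D)s_c\big)
\]
is injective. Then $c_1(\sA)\cdot\gamma\leqslant c\,c_1(\sQ)\cdot\gamma$.
\end{lemma}

\begin{proof}
Put $\rho=\rank\sA$ and $\rho'=c\rank\sQ-\rho\geqslant0$, and work first where the three sheaves are locally free. A local section $s$ of $\sS^{\oplus c}$ defines $\beta_s:\sA\to\sQ^{\oplus c}$, and $\bigwedge^\rho\beta_s$ is a homogeneous polynomial of degree $\rho$ in $s$. Polarizing and taking wedge products gives a morphism
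\[
\Sym^\rho(\sS^{\oplus c})\otimes{\textstyle\bigwedge^{\rho'}}(\sQ^{\oplus c})\longrightarrow(\det\sQ)^{\otimes c}\otimes(\det\sA)^{-1},
\]
which is non-zero by hypothesis. Since the target is a line bundle, the morphism extends across subsets of codimension $2$, hence to $W$. The source modulo torsion is $\gamma$-semipositive, so the target has non-negative degree on $\gamma$.
\end{proof}

\begin{lemma}\label{lem_big}
Let $E_1,\dots,E_r$ be prime divisors and $D$ a divisor on $W$. Suppose that $D\cdot\gamma>0$ for every movable class $\gamma$ orthogonal to all the $E_j$. Then $D+c\sum_jE_j$ is big for some integer $c\geqslant0$.
\end{lemma}

\begin{proof}
Otherwise the affine space $D+\sum_j\mathbb RE_j$ does not meet the big cone, which is open and convex. There is then a non-zero linear form $\gamma$ on $N^1(W)_{\mathbb R}$ which is non-negative on the cone and non-positive on the affine space. It is movable, it vanishes on the $E_j$, and $D\cdot\gamma\leqslant0$. This contradicts the hypothesis.
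\end{proof}

\subsection{Reduction to Maximal Variation}\label{ss_var}

Put $h=P_m(F)$ and $K_0=\CC(Y)$, so that $F$ is a variety over $\overline{K_0}$. We recall how the variation is read off from the Hilbert scheme, cf.\ \cite{Kol87}. Birational maps between varieties whose $m$-canonical maps are birational correspond bijectively to projective equivalences of their $m$-canonical images.

Consider the closure of the $\PGL_h$-orbit of the Hilbert point of the $m$-canonical image of $F$. Let $K\supseteq\CC$ be its smallest field of definition; then $K\subseteq K_0$. An algebraically closed field between $\CC$ and $\overline{K_0}$ contains $K$ if and only if the orbit has a point over it, that is, if and only if $F$ has a birational model over it. Thus
\[
\Var(f)=\operatorname{trdeg}_{\CC}K.
\]
Moreover, $K$ is the function field of the image of the rational map which sends $y\in Y$ to the orbit closure attached to $X_y$. So if $\Var(f)=\dim Y$, then over a dense open subset of $Y$ each birational class occurs in only finitely many fibres.

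The next reduction is the one used in \cite{Abr97}. We include a proof.

\begin{lemma}\label{lem_red}
There are a fibre space $f_1:X_1\to Y_1$ and a finite group $G$, acting as in Theorem \ref{thm_equiv}, such that:
\begin{itemize}
\item[\rm(a)] $\dim Y_1=\Var(f_1)=\Var(f)$, and the geometric generic fibre of $f_1$ becomes birational to $F$ over $\overline{K_0}$;
\item[\rm(b)] $G_0$ is isomorphic to a subgroup of $\Bir(F)$;
\item[\rm(c)] for every $n$ there is a dominant rational map $X^n_Y\dashrightarrow (X_1)^n_{Y_1}/G$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L$ be the function field of $F$. The group $\Gamma=\Gal(\overline{K_0}/K_0)$ acts on $L$ with finite orbits. Choose a birational model $F_0$ of $F$ over $\overline K\subseteq\overline{K_0}$, and let $M=\overline K(F_0)\subseteq L$.

For $\sigma\in\Gamma$, the field $\sigma(M)$ is the function field of a second model over $\overline K$. The birational maps between the two models are the points of a finite subscheme of $\PGL_h$ defined over $\overline K$, so they are all defined over $\overline K$. Hence $\sigma(M)=M$.

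Let $K_1$ be a finite extension of $K$ over which $F_0$ is defined, and let $M'\subseteq M$ be generated by the conjugates of $K_1(F_0)$. It is finitely generated, and $\Gamma$ acts on it through a finite group $G$ of automorphisms. By Galois theory $M'=K'(F_0)$, where $K'=M'\cap\overline K$ is finite over $K$ and $G$-stable. Let $f_1$ be a smooth projective $G$-equivariant model of the extension $K'\subseteq M'$. Then (a) and (b) hold.

Finally, the fraction field of $M'\otimes_{K'}\cdots\otimes_{K'}M'$ embeds $\Gamma$-equivariantly into that of $L\otimes_{\overline{K_0}}\cdots\otimes_{\overline{K_0}}L$. Taking invariants gives (c).
\end{proof}

\section{Pluricanonical Projections and the Number of Moduli}\label{sec_proj}

From here to the end of \S\ref{sec_equiv} we assume that $\Var(f)=\dim Y$. Choose a dense open set $Y^\circ\subseteq Y$ over which $f$ is smooth and $V:=f_*K_{X/Y}^{\otimes m}$ is a vector bundle compatible with base change. We also require that the $m$-canonical maps of the fibres over $Y^\circ$ be birational, and that each birational class occur only finitely often. Put $X^\circ=f^{-1}(Y^\circ)$.

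Let $\sP\to Y^\circ$ be the bundle of lines in $V^{\oplus(d+2)}$. By \eqref{eq_aN} it has dimension $N$. A point $p=(y,[s_0,\dots,s_{d+1}])$ of $\sP$ defines a rational map
\[
\varphi_p=(s_0:\dots:s_{d+1}):X_y\dashrightarrow\PP^{d+1}.
\]

\begin{prop}\label{prop_proj}
We have $N\leqslant P_a(F)$. For every $k\geqslant N$, the rational map
\[
\Psi_k:\sP\times_YX^k_Y\dashrightarrow(\PP^{d+1})^k,\qquad(p,x_1,\dots,x_k)\longmapsto\big(\varphi_p(x_1),\dots,\varphi_p(x_k)\big)
\]
is an immersion at a general point.
\end{prop}

\begin{proof}
There are three steps.

\paragraph{(A) The family of hypersurfaces.}
Since $X_y$ is not rational, $h\geqslant d+2$. A general linear projection of its $m$-canonical image to $\PP^{d+1}$ is birational onto a hypersurface. So there is a dense open set $\sP^\circ\subseteq\sP$ on which $\varphi_p$ is birational onto a hypersurface $\{H_p=0\}$ of fixed degree $\delta$, the map $p\mapsto[H_p]\in|\sO_{\PP^{d+1}}(\delta)|$ is a morphism, and the common divisorial part of the $s_j$ is the fixed part of $|mK_{X_y}|$.

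This morphism has finite fibres. Indeed, the hypersurface determines the birational class of $X_y$, which leaves finitely many choices for $y$. As $\Bir(X_y)$ is finite, there are then finitely many choices for $\varphi_p$. Two tuples defining the same map differ by a rational function, which has neither zeros nor poles by the condition on the common divisorial part. So $\varphi_p$ determines $p$. After shrinking $\sP^\circ$, we may therefore assume that $p\mapsto[H_p]$ is an immersion.

\paragraph{(B) The characteristic map.}
Fix $p\in\sP^\circ$ over $y$, and a local generator of the tautological line bundle of $\sP$ near $p$. In a local frame of $K_{X/Y}^{\otimes m}$, this generator is a $\CC^{d+2}$-valued function $\sigma$ on an open subset of $\sP\times_YX$. Let $z_1,\dots,z_d$ be local coordinates along the fibres of $f$. For $\tau\in T_p\sP$, choose locally a vector field $\tilde\tau$ along $X_y$ which lifts $\tau$, and set
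\[
J(\tau)=\det\Big(\sigma,\frac{\partial\sigma}{\partial z_1},\dots,\frac{\partial\sigma}{\partial z_d},\tilde\tau\sigma\Big).
\]
This does not depend on the lift. Multiplying $\sigma$ by a unit $u$ multiplies it by $u^{d+2}$, and a change of coordinates multiplies it by the Jacobian. Since $a=(d+2)m+1$, we obtain a linear map
\[
J:T_p\sP\longrightarrow H^0(X_y,K_{X_y}^{\otimes a}).
\]

At a general point of $X_y$, the first $d+1$ columns of the determinant span the kernel of the differential $dH_p(\sigma)$. Differentiating the identity $H_p(\sigma)=0$ along $\tilde\tau$ gives
\[
dH_p(\sigma)(\tilde\tau\sigma)=-(\tau H)(\sigma),
\]
where $\tau H$ is the derivative of the form $H_p$ in the direction $\tau$. If $J(\tau)=0$, it follows that $\tau H$ vanishes on the reduced hypersurface $\{H_p=0\}$. It is then a multiple of $H_p$, and $\tau=0$ by Step (A). Thus $J$ is injective, and $N\leqslant P_a(F)$.

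\paragraph{(C) Conclusion.}
For $k\geqslant N$ and general $x_1,\dots,x_k\in X_y$, no non-zero element of the $N$-dimensional space $J(T_p\sP)$ vanishes at all the $x_i$. Moreover $\varphi_p$ is defined and immersive at these points.

A tangent vector at $(p,x_1,\dots,x_k)$ consists of a vector $\tau\in T_p\sP$ together with lifts $\tilde\tau_i$ at the points $x_i$. If it is killed by $d\Psi_k$, then each $\tilde\tau_i\sigma$ is proportional to $\sigma(x_i)$. So $J(\tau)$ vanishes at every $x_i$, and $\tau=0$. The $\tilde\tau_i$ are then tangent to $X_y$ and killed by $d\varphi_p$, hence they vanish too.
\end{proof}

\section{Positivity of the Evaluation Sheaves}\label{sec_pos}

Let $G$ and $n$ be as in Theorem \ref{thm_equiv}. Note that $n>N\geqslant h$.

\subsection{A Model of the Quotient}

Shrink $Y^\circ$ so that it is $G$-stable, $G/G_0$ acts freely on it, and $G_0$ acts faithfully on each fibre over it. Consider the smooth variety $U=(X^\circ)^n_{Y^\circ}$ and the proper morphism
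\[
W^\flat:=U/G\longrightarrow Y^\circ/G.
\]
Suppose that a non-trivial element of $G$ fixes a point $(x_1,\dots,x_n)\in U$. Then it lies in $G_0$, and it acts non-trivially on each $T_{x_i}X_y$, since $X_y$ is connected. So it has at least $n$ eigenvalues different from $1$. As its order is at most $n$, its age is at least $1$ for every choice of a primitive root of unity. Therefore $U\to W^\flat$ is \'etale in codimension one, and $W^\flat$ has canonical singularities by the Reid-Tai criterion \cite[(4.11)]{Rei87}.

Compactify a resolution of $W^\flat$ to a fibre space $W_0\to B_0$, where $B_0$ is a smooth compactification of $Y^\circ/G$. Let $g:W\to B$ be a neat model of it, as in \S\ref{ss_facts}(A).

\begin{defn}
A prime divisor of $W$ is \emph{negligible} if it is exceptional over $W_0$, or if it has a centre of codimension at least $2$ on $W^\flat$. A movable class on $W$ is \emph{admissible} if it is orthogonal to all negligible divisors.
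\end{defn}

There are finitely many negligible divisors. A non-negligible prime divisor is of one of two types: either it dominates $B$ and comes from a divisor of $W^\flat$, or it maps onto a divisor of $B$.

\begin{lemma}\label{lem_crit}
If $K_W\cdot\gamma>0$ for every admissible class $\gamma$, then $W$ is of general type.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_big}, $K_W+E$ is big for some effective divisor $E$ with negligible components. Consider a rational pluricanonical form whose poles are all negligible. It is regular in codimension one on $W^\flat$, hence on the resolution, since $W^\flat$ is canonical. It is also regular along the remaining divisors of $W_0$. So it is regular on $W_0$, and therefore on $W$. Thus $H^0(W,\ell(K_W+E))=H^0(W,\ell K_W)$ for all $\ell\geqslant1$.
\end{proof}

\subsection{The Line Bundles Attached to the Factors}

Let $\sG\subseteq T_W$ be the kernel of $dg$. It is a saturated subsheaf of rank $nd$, and we put $K_\sG=\det\sG^*$. The decomposition
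\[
\Omega_{U/Y^\circ}=\bigoplus_{i=1}^n\pr_i^*\Omega_{X/Y}
\]
is $G$-invariant, so it descends to a decomposition of $\sG^*$ at the generic point of $W$. For $I\subseteq\{1,\dots,n\}$, let $\Omega_I\subseteq\sG^*$ be the saturated subsheaf given by the summands indexed by $I$. Set
\[
\Lambda_I=\det\Omega_I,\qquad\Lambda_i=\Lambda_{\{i\}}.
\]
In particular $\Lambda_{\{1,\dots,n\}}=K_\sG$.

\begin{lemma}\label{lem_average}
We have $\sum_{i\in I}\Lambda_i\leqslant\Lambda_I$. For every movable class $\gamma$ and every $1\leqslant k\leqslant n$, there is a set $I$ with $k$ elements such that
\[
\Lambda_I\cdot\gamma\leqslant\frac kn\,K_\sG\cdot\gamma.
\]
\end{lemma}

\begin{proof}
The natural morphisms of torsion free sheaves
\[
\bigoplus_{i\in I}\Omega_{\{i\}}\longrightarrow\Omega_I\longrightarrow\bigoplus_{i\in I}\Omega_I/\Omega_{I\setminus\{i\}}
\]
are generically isomorphisms. The determinant of the first gives the first assertion. The determinant of the second gives
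\[
\sum_{i\in I}\Lambda_{I\setminus\{i\}}\leqslant(|I|-1)\Lambda_I.
\]
So if $|I|\geqslant2$, one can remove an element from $I$ without increasing $\Lambda_I\cdot\gamma/|I|$. Start from $\{1,\dots,n\}$ and repeat.
\end{proof}

\subsection{Semipositivity}

Let $|I|\geqslant h$. A non-zero $m$-canonical form on a fibre does not vanish at a general $|I|$-tuple of points chosen in advance. Hence the $G$-equivariant evaluation map from the pull-back of $V$ to $\bigoplus_{i\in I}\pr_i^*K_{X/Y}^{\otimes m}$ is generically injective on $U$. Its image descends to the generic point of $W$. Taking the saturation, we obtain an exact sequence of torsion free sheaves on $W$:
\begin{equation}\label{eq_SQ}
0\longrightarrow\sS_I\longrightarrow\sE_I:=\bigoplus_{i\in I}\Lambda_i^{\otimes m}\longrightarrow\sQ_I\longrightarrow0.
\end{equation}

\begin{prop}\label{prop_pos}
Let $\gamma$ be an admissible class. Then $\sS_I$ and $\sQ_I$ are $\gamma$-semipositive, $\Lambda_i\cdot\gamma\geqslant0$ for all $i$, and
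\[
c_1(\sQ_I)\cdot\gamma\leqslant m\,\Lambda_I\cdot\gamma.
\]
\end{prop}

\begin{proof}
Blow up $Y$ so that it maps to $B$, and then choose $f':X'\to Y'$ as in \S\ref{ss_facts}(B) and $V'$ as in \S\ref{ss_facts}(C). Let $Z$ be a smooth projective model of $(X')^n_{Y'}$ with morphisms
\[
\pr_i:Z\to X',\qquad q:Z\to Y',\qquad\pi:Z\to W.
\]
The morphism $\pi$ is generically finite. Call a prime divisor $E'\subseteq Z$ \emph{relevant} if $E:=\pi(E')$ is a non-negligible divisor. In that case $q(E')$ has codimension at most one in $Y'$. Hence, over its generic point, $V'$ is defined and $f'$ is semistable.

Evaluation gives a rational map $q^*V'\dashrightarrow\pi^*\sE_I$. We first show that it is regular along every relevant divisor $E'$.

\paragraph{(A) The case where $E$ dominates $B$.}
Then $E$ comes from a divisor of $W^\flat$, and $U\to W^\flat$ is \'etale over its generic point. There $\Lambda_i$ pulls back to $\pr_i^*K_{X/Y}$. The generic fibre of $V'$ consists of the $\CC(Y')$-linear combinations of regular $m$-canonical forms on the generic fibre of $f$. Their evaluations are therefore regular along $E'$.

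\paragraph{(B) The case where $g(E)$ is a divisor.}
Let $z$ and $u$ be local equations of $E$ and $g(E)$, so that $g^*u$ is a unit times $z^l$ with $l\geqslant1$. Any local section $\xi$ of $\sG$ kills $g^*u$. It follows that $\xi(z)/z$ is regular along $E$, that is, $\xi$ is logarithmic along $E$.

Near a general point of $E'$, the map $\pi$ has the form $(z',z_2,\dots)\mapsto(z'^{\,l'},z_2,\dots)$. So $\xi$ lifts to a vector field which is regular and logarithmic along $E'$. This lift kills $\CC(Y')$, because $\CC(Y')$ is algebraic over $\CC(B)$.

Let $\theta$ be a generator of $K_{X'/Y'}$ at the generic point of $\pr_i(E')$, induced by a logarithmic $d$-form $\tilde\theta$. The form $\pr_i^*\tilde\theta$ has at most logarithmic poles along $E'$. Hence its value on the lifts of any $d$ local sections of $\sG$ is regular along $E'$. At the generic point of $E$, the line bundle $\Lambda_i$ is a subbundle of $\bigwedge^d\sG^*$. So $\pr_i^*\theta$ is a regular section of $\pi^*\Lambda_i$ along $E'$. Local sections of $V'$ are regular multiples of $\theta^{\otimes m}$, and the required regularity follows.

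\paragraph{(C) Application of weak positivity.}
Let $\sR$ be a torsion free quotient of $\sS_I$ of rank $r\geqslant1$. Since $\sS_I$ is a subbundle of $\sE_I$ in codimension one, we obtain a non-zero rational map
\[
q^*{\textstyle\bigwedge^r}V'\dashrightarrow\pi^*\det\sR
\]
which is regular along the relevant divisors. Fix $H$ ample on $Y'$ and $\ell\geqslant1$. By \S\ref{ss_facts}(C), some positive multiple of $\ell\,\pi^*c_1(\sR)+q^*H$ has a non-zero rational section with no relevant pole. The push-forward of its divisor by $\pi$ can have negative coefficients only along negligible divisors. Therefore
\[
\ell\deg(\pi)\,c_1(\sR)\cdot\gamma+(\pi_*q^*H)\cdot\gamma\geqslant0.
\]
Letting $\ell\to\infty$ gives $c_1(\sR)\cdot\gamma\geqslant0$. Thus $\sS_I$ is $\gamma$-semipositive.

The projection $\sS_I\to\Lambda_i^{\otimes m}$ is non-zero for $i\in I$, so $\Lambda_i\cdot\gamma\geqslant0$; taking $I=\{1,\dots,n\}$ covers every $i$. Consequently $\sE_I$ and its quotient $\sQ_I$ are $\gamma$-semipositive. Finally, \eqref{eq_SQ} and Lemma \ref{lem_average} give
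\[
c_1(\sQ_I)\cdot\gamma=m\sum_{i\in I}\Lambda_i\cdot\gamma-c_1(\sS_I)\cdot\gamma\leqslant m\,\Lambda_I\cdot\gamma.\qedhere
\]
\end{proof}

\section{Fibre Powers of Families of Maximal Variation}\label{sec_equiv}

\subsection{The Second Fundamental Form}

Let $|I|\geqslant N$. Denote by $\sD_I$ the sheaf of first order differential operators on $\sE_I$ which have scalar symbol and preserve each summand. In local frames such an operator acts on the $i$-th summand as $\xi+c_i$, where $\xi$ is a vector field and the $c_i$ are functions. There is an exact sequence of vector bundles
\[
0\longrightarrow\sO_W^{\oplus I}\longrightarrow\sD_I\longrightarrow T_W\longrightarrow0.
\]
By the Leibniz rule, the formula $\beta_I(D)s=Ds \bmod\sS_I$ defines an $\sO_W$-linear morphism
\[
\beta_I:\sD_I\longrightarrow\sHom(\sS_I,\sQ_I).
\]

Let $\sG^I\subseteq\sG$ be the annihilator of $\Omega_I$. It is saturated in $T_W$, and
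\begin{equation}\label{eq_GI}
c_1(\sG^I)=\Lambda_I-K_\sG.
\end{equation}
Near a general point $w$, we identify $W$ with an open subset of $U$, and we use frames of the $\Lambda_i^{\otimes m}$ pulled back from $X$ by $\pr_i$. Then $\sG^I(w)$ consists of the tangent vectors killed by $d\pr_i$ for all $i\in I$.

\begin{lemma}\label{lem_kernel}
Let $w$ be a general point, and let $s_0,\dots,s_{d+1}\in\sS_I(w)$ be general vectors. For $D=(\xi+c_i)_{i\in I}\in\sD_I(w)$, the following are equivalent:
\begin{itemize}
\item[\rm(i)] $\beta_I(D)=0$;
\item[\rm(ii)] $\beta_I(D)s_j=0$ for $0\leqslant j\leqslant d+1$;
\item[\rm(iii)] $\xi\in\sG^I(w)$ and all the $c_i$ are equal.
\end{itemize}
\end{lemma}

\begin{proof}
Clearly (i) implies (ii). Near $w$, the sheaf $\sS_I$ is generated by sections whose $i$-th component is pulled back by $\pr_i$ for each $i\in I$. So (iii) implies (i).

Assume (ii). Write $w=(x_1,\dots,x_n)$, lying over $y$, and identify $\sS_I(w)$ with $V(y)$. Extend elements of $V(y)$ to constant sections in a local trivialization of $V$, and regard these as functions near each $x_i$ by means of the chosen frames. Condition (ii) says that there are $t_0,\dots,t_{d+1}\in V(y)$ with
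\begin{equation}\label{eq_kernel}
\xi(s_j\circ\pr_i)-t_j(x_i)=-c_i\,s_j(x_i)\qquad(i\in I,\ 0\leqslant j\leqslant d+1).
\end{equation}
Move the points $x_i$, $i\in I$, with the velocity given by $\xi$, and move the tuple $s=(s_j)$ with velocity $-t=(-t_j)$. This defines a tangent vector at a general point of $\sP\times_YX_Y^{|I|}$. By \eqref{eq_kernel} it is killed by $d\Psi_{|I|}$, so it is zero by Proposition \ref{prop_proj}. This means that $\xi\in\sG^I(w)$ and that $t=cs$ for a scalar $c$. As $s(x_i)\neq0$, equation \eqref{eq_kernel} now gives $c_i=c$ for every $i\in I$.
\end{proof}

We can now bound the contribution of the base.

\begin{prop}\label{prop_key}
For every admissible class $\gamma$ and every $I$ with $|I|\geqslant N$,
\[
(K_\sG-K_W)\cdot\gamma\leqslant a\,\Lambda_I\cdot\gamma.
\]
\end{prop}

\begin{proof}
Let $\sA$ be the image of $\beta_I$, which is torsion free. By the equivalence of (i) and (ii) in Lemma \ref{lem_kernel}, Lemma \ref{lem_slope} applies with $c=d+2$. Together with Proposition \ref{prop_pos} it gives
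\[
c_1(\sA)\cdot\gamma\leqslant(d+2)\,c_1(\sQ_I)\cdot\gamma\leqslant(d+2)m\,\Lambda_I\cdot\gamma.
\]
By the equivalence of (i) and (iii), $\ker\beta_I$ is an extension of a subsheaf of full rank of $\sG^I$ by the sheaf $\sO_W$ of scalar operators. Hence $c_1(\ker\beta_I)\leqslant c_1(\sG^I)$. Since $c_1(\sD_I)=-K_W$, formula \eqref{eq_GI} yields
\[
c_1(\sA)\geqslant K_\sG-K_W-\Lambda_I.
\]
The proposition follows from these two inequalities.
\end{proof}

\subsection{Strict Positivity of the Contribution of the Fibres}

The next statement plays the part which Koll\'ar's bigness theorem \cite{Kol87} plays in \cite{Abr97}. Here it follows directly from Lemma \ref{lem_kernel}.

\begin{prop}\label{prop_strict}
We have $K_\sG\cdot\gamma>0$ for every admissible class $\gamma$.
\end{prop}

\begin{proof}
Suppose that $K_\sG\cdot\gamma\leqslant0$. By Lemma \ref{lem_average} and Proposition \ref{prop_pos}, we then have $\Lambda_i\cdot\gamma=0$ for all $i$. Take $I=\{1,\dots,n\}$. The Pl\"ucker coordinates of $\sS_I\subseteq\sE_I$ are sections
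\[
p_A\in H^0\Big(W,(\det\sS_I)^{-1}\otimes\bigotimes_{i\in A}\Lambda_i^{\otimes m}\Big),\qquad A\subseteq I,\ |A|=h.
\]
Let $\mathcal B$ be the set of those $A$ with $p_A\neq0$. For $A\in\mathcal B$, the divisor of $p_A$ has degree $-c_1(\sS_I)\cdot\gamma\leqslant0$ on $\gamma$. So all its components are orthogonal to $\gamma$.

Outside these divisors, local frames of $\det\sS_I$ and of the $\Lambda_i^{\otimes m}$ turn $(p_A)_{A\in\mathcal B}$ into a map to $(\CC^*)^{\mathcal B}$. Changes of frames act through a homomorphism $(\CC^*)^{n+1}\to(\CC^*)^{\mathcal B}$. Its cokernel $T$ is a torus, and we obtain a rational map $W\dashrightarrow T$.

This map is an immersion at a general point. Indeed, suppose that its differential kills $\xi$. Then there are scalars $c_i$ such that $D=(\xi+c_i)_{i\in I}$ sends the Pl\"ucker vector to a multiple of itself at that point. This means that $\beta_I(D)=0$. Since $\sG^I=0$, Lemma \ref{lem_kernel} gives $\xi=0$.

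Consequently there are $\dim W$ algebraically independent rational functions on $W$ which are Laurent monomials in the $p_A$. The sum of their polar divisors is big. It is also orthogonal to the movable class $\gamma$, which is impossible.
\end{proof}

\subsection{End of the Proof of Theorem \ref{thm_equiv}}

Let $\gamma$ be an admissible class. By Lemma \ref{lem_average}, there is a set $I$ with $N$ elements such that $\Lambda_I\cdot\gamma\leqslant\frac NnK_\sG\cdot\gamma$. Since $n>aN$, Propositions \ref{prop_key} and \ref{prop_strict} give
\[
K_W\cdot\gamma\geqslant\Big(1-\frac{aN}{n}\Big)K_\sG\cdot\gamma>0.
\]
By Lemma \ref{lem_crit}, $W$ is of general type. The last assertion of the theorem is the case $G=\{1\}$.\qed

\section{The Order of Growth of the Exponent}\label{sec_end}

\subsection{Proof of the Main Theorem}

\paragraph{(A) The explicit bound.}
The family $f_1$ of Lemma \ref{lem_red} has the same invariants $a$, $N$ and $P_a$ as $f$. Proposition \ref{prop_proj}, applied to $f_1$, gives $N\leqslant P_a(F)$. Under condition (I), Theorem \ref{thm_equiv} shows that $(X_1)^n_{Y_1}/G$ is of general type. This variety has dimension $nd+\Var(f)$ and is dominated by $X^n_Y$.

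\paragraph{(B) The bound in terms of the volume.}
By \cite{HM06,Tak06}, there is an integer $r_d$ such that the $m$-canonical map of every $d$-dimensional variety of general type is birational for all $m\geqslant r_d$. In particular $r_d^d\vol(F)\geqslant1$. By \cite[Theorem 1.1]{HMX13}, there is a constant $c_d$ such that $|\Bir(F)|\leqslant c_d\vol(F)$.

Take $m=r_d$. The $a$-canonical image of $F$ is a non-degenerate variety of dimension $d$ and of degree at most $a^d\vol(F)$. Its degree exceeds its codimension, so
\[
P_a(F)\leqslant a^d\vol(F)+d\leqslant(a^d+d\,r_d^d)\vol(F)<2a^d\vol(F).
\]
Hence condition (II) implies condition (I) for this $m$ if we set
\begin{equation}\label{eq_Cd}
C_d=\max\Big\{2\big((d+2)r_d+1\big)^{d+1},\ c_d\Big\}.
\end{equation}

\paragraph{(C) Optimality.}
For $t\geqslant1$, let $Y$ be the linear system of divisors of bidegree $(t+2,d+2)$ on $P=\PP^1\times\PP^d$, and let $X\subseteq P\times Y$ be the universal divisor. A smooth member has very ample canonical bundle $\sO(t,1)$, and
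\[
\vol(F)=(d+1)^2t+2<(t+3)\binom{2d+2}{d}-1=\dim Y.
\]
If $n\leqslant\dim Y$, then $n$ general points of a general member impose independent conditions on $Y$. Therefore $X^n_Y$ is birational to a projective bundle over an open subset of $P^n$. It is thus rational, and dominates no positive-dimensional variety of general type.\qed

\subsection{Curves and Surfaces}

\begin{proof}[Proof of Theorem \ref{thm_low}]
Let $Y$ be a component of the preimage of $Z$ in the fine moduli space of curves with a level $3$ structure, and let $X\to Y$ be the universal curve. The stabilizer of $Y$ in $\operatorname{Sp}_{2g}(\mathbb Z/3)$ acts on $X$; let $G$ be its image in the automorphism group of $X$. The preimage of $Z$ in $M_{g,n}$ is birational to $X^n_Y/G$.

After passing to smooth projective equivariant models, we apply Theorem \ref{thm_equiv}. An automorphism of a curve of genus $g$ has order at most $4g+2$, by Wiman's bound \cite{Har66}. The other quantities depend on the general curve of $Z$ as follows:
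\[
\begin{array}{l|c|c|c|c|c}
 & m & a & P_m & \dim Z\leqslant & aN\leqslant\\ \hline
\text{non-hyperelliptic} & 1 & 4 & g & 3g-3 & 24g-16\\
\text{hyperelliptic, }g\geqslant3 & 2 & 7 & 3g-3 & 2g-1 & 77g-77\\
g=2 & 3 & 10 & 5 & 3 & 170
\end{array}
\]
This proves the assertions about curves.

For surfaces one can take $m=5$ by \cite{Bom73}. Then $a=21$ and $P_{21}=210K^2+\chi$, so that $aN\leqslant4410K^2+21\chi$. Moreover $e(F)\leqslant42^2K^2<4410K^2$ by \cite{Xia95}. Condition (I) of the Main Theorem is therefore satisfied.
\end{proof}

\end{document}
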